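\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathcal N}
\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\cd}{\operatorname{cd}}

\begin{document}

\title{The zero-in-the-spectrum problem in low dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that zero lies in the spectrum of the Laplacian on the universal
covering of every finite $2$-complex, and that no group of cohomological
dimension at most two is $\ell^2$-invisible. For universal coverings of closed
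$4$-manifolds we reduce the problem to the aspherical case. We also show that
no $3$-dimensional Poincar\'e duality group has property (T).
\end{abstract}

\maketitle

\section{Introduction}

In \cite{LRS} L\"uck, Reich and Schick read the spectrum near zero of a
$\Gamma$-space $X$ from the modules $H_p^\Gamma(X;\N(\Gamma))$ over the group
von Neumann algebra. They treat these as purely algebraic modules and admit
arbitrary $\N(\Gamma)$-modules. This lets them use subgroups which satisfy no
finiteness condition. They obtain upper bounds for capacities, that is, they
show that there is not too much spectrum near zero.

In this paper we also allow arbitrary groups, but consider the opposite problem, whether there
has to be any spectrum near zero. The zero-in-the-spectrum question of Gromov
and Lott \cite{Gromov,Lott} asks whether zero always lies in the spectrum of
the Laplacian on forms of some degree, for a complete Riemannian manifold or for
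the universal covering of a finite complex. The answer is yes for complete
surfaces, for universal coverings of closed $3$-manifolds (by geometrization),
and for universal coverings of closed aspherical manifolds satisfying the strong
Novikov conjecture; see \cite{Lott} and \cite[Chapter 12]{Lueck}. Farber and
Weinberger \cite{FW} found counterexamples among finite $3$-complexes and
closed manifolds of dimension at least $6$; see also \cite{HRS}. Lott discusses
$2$-complexes and $4$-manifolds, and to our knowledge both cases have remained
open. A group is called $\ell^2$-invisible if all its homology with
coefficients in $\N(\Gamma)$ vanishes. Sauer and Thumann \cite{ST} found such
groups of type $F_\infty$ and asked for one of type $F$; see
\cite[Question 4.19]{BGGS} for a recent account.

Our main result is Theorem \ref{main}. It gives a positive answer for all
$2$-complexes, for all groups of cohomological dimension at most $2$, and for
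all $3$-dimensional Poincar\'e duality groups. It also gives a positive answer
for every closed $4$-manifold which is not aspherical, so that in dimension $4$
the strong Novikov conjecture implies the full statement. We do not settle the
aspherical $4$-dimensional case unconditionally. Theorem \ref{capacity} is a
sharp quantitative version: a finite $L^2$-acyclic $2$-complex which is not a
homotopy circle has second Novikov-Shubin invariant at most $2$. Proposition
\ref{examples} gives counterexamples among closed $5$-manifolds and complete
$3$-manifolds.

The method also applies to groups with property (T). Theorem \ref{kazhdan} says
that such a group is never a $3$-dimensional Poincar\'e duality group. Rudd
\cite{Rudd} proved this for residually finite groups. The theorem also says that
$H^2(\Gamma;\zz\Gamma)$ is free abelian if $\Gamma$ is finitely presented and
has property (T). Whether this holds for all finitely presented groups is an
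old question \cite{GM}.

The proofs combine two steps, both in Section \ref{modules}. First, if the
modules $H_p^\Gamma(X;\N(\Gamma))$ vanish, then so does cohomology with coefficients in every
$\N(\Gamma)$-module, normal or not. This reaches all representations induced
from amenable subgroups. Second, suppose that an integral $2$-cocycle has a
square summable real primitive $f$. Then $e^{2\pi if}$ defines a unitary
representation, and the vanishing of its \emph{first} cohomology produces an
integral primitive. A link between circle-valued $1$-cocycles and first
$L^2$-cohomology appears in a different setting in \cite{PS}.

We write $\alpha_p$ for the Novikov-Shubin invariant of the $p$-th differential
and $c_p=1/\alpha_{p+1}$ for the capacity, as in \cite{LRS}. Thus
$c_1(\zz^2)=1/2$. Groups are discrete, and no finiteness is assumed unless it
is stated.

\section{Cohomology of modules}\label{modules}

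Let $X$ be a free $\Gamma$-$CW$-complex with cellular chain complex $C_*(X)$.
For a $\zz\Gamma$-module $V$ put
$$H_p^\Gamma(X;\N(\Gamma))=H_p\bigl(\N(\Gamma)\otimes_{\zz\Gamma}C_*(X)\bigr),
\qquad H^p_\Gamma(X;V)=H^p\bigl(\Hom_{\zz\Gamma}(C_*(X),V)\bigr).$$

\begin{definition}
We call $X$ \emph{$n$-invisible} if $H_p^\Gamma(X;\N(\Gamma))=0$ for $p\le n$,
and \emph{invisible} if this holds for all $p$. A group is ($n$-)invisible if
$E\Gamma$ is.
\end{definition}

Let $X$ be a regular $\Gamma$-covering of a finite complex or of a closed
Riemannian manifold. Then $X$ is $n$-invisible if and only if zero is not in the
spectrum of $\Delta_p$ on $X$ for any $p\le n$ \cite[Lemma 12.3]{Lueck}.

For a $\Gamma$-set $S$ we regard the permutation module $\zz S$ as a submodule
of $\ell^2(S)$, with action $(g\xi)(x)=\xi(g^{-1}x)$. Note that
\begin{equation}\label{integral}
\zz S=\{\xi\in\ell^2(S)\mid \xi\text{ takes integer values}\}.
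\end{equation}

\begin{definition}
A unitary representation $\rho$ of $\Gamma$ on $\ell^2(S)$ is \emph{monomial}
if $\rho(g)\xi=u_g\cdot g\xi$ for functions $u_g\colon S\to S^1$.
\end{definition}

\begin{proposition}\label{vanishing}
Suppose that $X$ is $n$-invisible. Then $H^p_\Gamma(X;V)=0$ for $p\le n$ in each
of the following cases.
\begin{enumerate}
\item $V$ is an arbitrary $\N(\Gamma)$-module.
\item $V$ is a monomial representation on $\ell^2(S)$, where all stabilizers of
$S$ are amenable.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The complex $D_*=\N(\Gamma)\otimes_{\zz\Gamma}C_*(X)$ consists of free
modules, is zero in negative degrees and is exact in degrees $\le n$. By
induction on $p$ there are $\N(\Gamma)$-maps $s\colon D_p\to D_{p+1}$ with
$\partial s+s\partial=\id$ in degrees $\le n$. They contract
$\Hom_{\N(\Gamma)}(D_*,V)=\Hom_{\zz\Gamma}(C_*(X),V)$ in these degrees.

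(2) The representation is a Hilbert sum of representations induced from
characters of amenable subgroups. By Hulanicki's theorem and the continuity of
induction \cite[Appendices F and G]{BHV} it is weakly contained in the regular
representation. So it extends to $C^*_r(\Gamma)\subset\N(\Gamma)$. A
representation of a $C^*$-subalgebra is contained in the restriction of a
representation of the larger algebra \cite[2.10.2]{Dixmier}. Hence $V$ is, as a
$\zz\Gamma$-module, a direct summand of an $\N(\Gamma)$-module, and (1) applies.
\end{proof}

The next theorem carries the information from $\ell^2(S)$ back to $\zz S$.

\begin{theorem}\label{injective}
Let $X$ be a simply connected free $\Gamma$-$CW$-complex and $S$ a $\Gamma$-set
without finite orbits. Consider the map induced by the inclusion,
$$\iota^p\colon H^p_\Gamma(X;\zz S)\longrightarrow H^p_\Gamma(X;\ell^2(S)).$$
\begin{enumerate}
\item The maps $\iota^0$ and $\iota^1$ are injective.
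\item If $H^1(\Gamma;\rho)=0$ for every monomial representation $\rho$ on
$\ell^2(S)$, then $\iota^2$ is injective.
\item Suppose that $\Gamma$ is finitely generated, is not virtually $\zz^k$ with
$k\le2$, and satisfies $b_1^{(2)}(\Gamma)=0$. Then $\iota^2$ is injective for
$S=\Gamma$.
\end{enumerate}
\end{theorem}

The target of $\iota^p$ is ordinary cohomology; no closure is taken.

\begin{proof}
We have $H^p_\Gamma(X;V)=H^p(\Gamma;V)$ for $p\le1$, and a natural exact sequence
$$0\to H^2(\Gamma;V)\to H^2_\Gamma(X;V)\to\Hom_{\zz\Gamma}(H_2(X),V).$$
The last term embeds when we pass from $\zz S$ to $\ell^2(S)$. So the kernel of
$\iota^2$ comes from the kernel of the corresponding map for $\Gamma$. We may
therefore work with the standard cochains of $\Gamma$, for which
$$\delta v(g)=gv-v,\qquad \delta f(g,h)=gf(h)-f(gh)+f(g).$$
If an integral cochain has a primitive with values in $\ell^2(S)$, we can take
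the primitive to be real by passing to its real part.

(1) The claim for $\iota^0$ is clear. Suppose that $v\in\ell^2(S;\rr)$ and that
$\delta v$ has values in $\zz S$. Then $v$ is constant modulo $\zz$ on each
orbit. The orbits are infinite and $v$ is square summable, so these constants
are zero. By \eqref{integral} we get $v\in\zz S$.

(2) Let $\beta$ be a $2$-cocycle with values in $\zz S$, and suppose that
$\beta=\delta f$ with $f\colon\Gamma\to\ell^2(S;\rr)$. For any function
$\xi\colon S\to\cc$ put
$$\rho(g)\xi=e^{2\pi if(g)}\cdot g\xi .$$
Since $f(g)+gf(h)-f(gh)$ takes integer values, $\rho(g)\rho(h)=\rho(gh)$. So
$\rho$ is an action on all functions, and it restricts to a monomial
representation on $\ell^2(S)$. For the constant function $\mathbf 1$ we have
$$\rho(g)\mathbf 1-\mathbf 1=e^{2\pi if(g)}-\mathbf 1\in\ell^2(S).$$
This is a $1$-cocycle for $\rho$. By hypothesis it equals $\xi-\rho(g)\xi$ for
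some $\xi\in\ell^2(S)$. Hence $w=\mathbf 1+\xi$ is fixed by $\rho$.

It follows that $|w|$ is constant on each orbit. As $\xi$ takes arbitrarily
small values on each orbit, $|w|=1$ everywhere. Write $w=e^{2\pi iv}$ with
$v\colon S\to[-\frac12,\frac12]$. Then $4|v|\le|w-1|=|\xi|$, so
$v\in\ell^2(S;\rr)$. The equation $\rho(g)w=w$ says that
$$m(g)=f(g)+gv-v$$
takes integer values. By \eqref{integral}, $m(g)\in\zz S$. Since
$\delta m=\delta f=\beta$, the class of $\beta$ vanishes in
$H^2(\Gamma;\zz S)$.

(3) Let $\beta$, $f$ and $\rho$ be as above, with $S=\Gamma$. Put
$w(x)=\exp\bigl(2\pi i\,f(x)(x)\bigr)$. Evaluating the congruence
$f(x)\equiv f(g)+gf(g^{-1}x)$ modulo $\zz$ at the point $x$ shows that
$\rho(g)w=w$. Hence $gw-w\in\ell^2(\Gamma)$ for all $g$. So the gradient $dw$
on the Cayley graph with edges $\{x,s^{-1}x\}$, $s$ a generator, is square
summable. Since $b_1^{(2)}(\Gamma)=0$, there are finitely supported functions
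$w_k$ with $dw_k\to dw$ in $\ell^2$.

By a theorem of Varopoulos \cite[Theorem 3.24]{Woess} the Cayley graph is
transient. So there is a square summable function $\theta$ on the edges with
$\langle d\xi,\theta\rangle=\xi(1)$ for all finitely supported $\xi$. Let
$\theta_x$ be its right translate to the vertex $x$, and put
$$w_0(x)=\langle dw,\theta_x\rangle=\lim_{k\to\infty}w_k(x).$$
Then $dw_0=dw$, so $w-w_0$ is constant. Moreover $\theta_x\to0$ weakly as
$x\to\infty$, so $w_0$ vanishes at infinity. After multiplying $w$ by a scalar
of modulus one we may assume that $w(x)\to1$ as $x\to\infty$.

Write $w=e^{2\pi iv}$ with $|v|\le\frac12$. Now $m(g)=f(g)+gv-v$ takes integer
values and vanishes at infinity. Thus $m(g)\in\zz\Gamma$, and again
$\delta m=\beta$.
\end{proof}

\begin{theorem}\label{obstruction}
Let $X$ be a simply connected, $2$-invisible, free $\Gamma$-$CW$-complex. Then
for every $\Gamma$-set $S$ with amenable stabilizers
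$$H^p_\Gamma(X;\zz S)=0\qquad\text{for }p\le2.$$
\end{theorem}

\begin{proof}
By Proposition \ref{vanishing} we have $H^p_\Gamma(X;\rho)=0$ for $p\le2$ and
every monomial representation $\rho$ on $\ell^2(S)$. For $p=0$ this shows that
$S$ has no finite orbit. For $p=1$ it gives the hypothesis of Theorem
\ref{injective}(2). So $\iota^0$, $\iota^1$ and $\iota^2$ are injective, and
their targets are zero.
\end{proof}

For groups with property (T) we also need a uniform estimate. The ultraproduct
argument below is a known one; compare \cite{BS}. Let $s_1,\dots,s_n$ generate
$\Gamma$. Let $R$ be a finite set of relations whose translates generate the
first homology of the Cayley graph. Such a set exists if $\Gamma$ is of type
$FP_2$. For unitary operators $U=(U_1,\dots,U_n)$ on a Hilbert space $V$ use Fox
derivatives to define $d_0\colon V\to V^n$ and $d_1\colon V^n\to V^R$ by
$$(d_0\xi)_j=U_j\xi-\xi,\qquad
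(d_1b)_r=\sum_j\frac{\partial r}{\partial s_j}(U)\,b_j .$$
The fundamental formula of Fox calculus gives $(d_1d_0\xi)_r=r(U)\xi-\xi$.

\begin{lemma}\label{uniform}
Suppose that $\Gamma$ has property (T). There are $c,\epsilon_0>0$ and a finite
set $R'$ of relations of $\Gamma$ such that
$$\|d_0^*b\|+\|d_1b\|\ge c\,\|b\|\qquad\text{for all }b\in V^n$$
whenever $\|r(U)-1\|\le\epsilon_0$ for all $r\in R'$. In particular
$H_1(\Gamma;V)=0$ for every unitary representation $V$.
\end{lemma}

\begin{proof}
Suppose not, and enumerate the relations of $\Gamma$. For each $k$ there are then
a tuple $U^{(k)}$ satisfying the first $k$ relations up to $1/k$ and a unit
vector $b_k$ with $\|d_0^*b_k\|+\|d_1b_k\|<1/k$. The Hilbert space ultraproduct
is a unitary representation of $\Gamma$. In it, $b=(b_k)$ is a unit vector with
$d_1b=0$ and $d_0^*b=0$. By the choice of $R$ it defines a $1$-cocycle. By the
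Delorme-Guichardet theorem \cite[Theorem 2.12.4]{BHV} we have $b=d_0\xi$ for some
$\xi$. Then $\|b\|^2=\langle d_0^*b,\xi\rangle=0$, a contradiction.

If $U$ is a representation, the estimate shows that $d_0d_0^*+d_1^*d_1$ is
invertible. So the adjoint complex $V^R\to V^n\to V$ is exact in the middle, and
its middle homology is $H_1(\Gamma;V)$.
\end{proof}

\section{Spectra of groups and spaces}\label{spaces}

In this section $Y$ is a connected $CW$-complex with fundamental group $\Gamma$
and universal covering $\widetilde Y$. We write
$H^p(Y;V)=H^p_\Gamma(\widetilde Y;V)$. We say that $Y$ satisfies
\emph{$n$-dimensional Poincar\'e duality} if there is a character
$\omega\colon\Gamma\to\{\pm1\}$ with
$H^p(Y;V)\cong H_{n-p}(Y;V\otimes\zz^\omega)$ for all $p$ and all
$\zz\Gamma$-modules $V$. This includes closed $n$-manifolds and classifying
spaces of $PD_n$-groups.

\begin{theorem}\label{main}
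\begin{enumerate}
\item If $\dim Y\le2$, then $\widetilde Y$ is not $2$-invisible. In particular,
zero lies in the spectrum of the Laplacian on the universal covering of every
finite $2$-complex.
\item A group of cohomological dimension at most $2$ is not $2$-invisible.
\item A group which has a finite presentation with more generators than
relations is not $1$-invisible.
\item Suppose that $Y$ satisfies $n$-dimensional Poincar\'e duality and that
$\widetilde Y$ is $2$-invisible. Then
$H_{n-2}(H\backslash\widetilde Y;\zz)=0$ for every amenable subgroup
$H\subset\ker\omega$. It follows that $n\ne3$. If $n=4$, then $Y$ is aspherical
and $\Gamma$ does not contain $\zz^2$.
\item Let $M$ be a closed oriented Riemannian $4$-manifold. Then zero lies in
the spectrum of the Laplacian on $\widetilde M$ if $M$ is not aspherical, or if
$\pi_1(M)$ contains $\zz^2$, or if $\pi_1(M)$ satisfies the strong Novikov
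conjecture.
\end{enumerate}
\end{theorem}

Here the strong Novikov conjecture is the rational injectivity of the assembly
map $K_*(B\Gamma)\to K_*(C_r^*(\Gamma))$.

\begin{proof}
(1) and (2). Let $X$ be $\widetilde Y$ or $E\Gamma$ respectively. Then $C_*(X)$ is
chain homotopy equivalent to a complex $P_*$ of projective modules concentrated
in degrees $0,\dots,d$ with $d\le2$. Choose $d$ minimal. The identity of $P_d$
represents a non-zero class in $H^d_\Gamma(X;P_d)$. For $d=0$ this holds because
$H_0(X)\neq0$. For $d>0$ it holds because otherwise $P_d\to P_{d-1}$ would be
split injective and we could shorten $P_*$. Now $P_d$ is a direct summand of
$\zz S$ for a free $\Gamma$-set $S$. So $H^d_\Gamma(X;\zz S)\ne0$, and by Theorem
\ref{obstruction} the space $X$ is not $2$-invisible.

(3) Let $Y$ be the presentation complex, with $k$ generators and $l<k$ relations.
If $\Gamma$ is $1$-invisible, then
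$\N(\Gamma)^l\to\N(\Gamma)^k\to\N(\Gamma)\to0$ is exact. The kernel of the first
map is then a direct summand of von Neumann dimension $l-k+1\le0$, so it is zero.
Thus $\widetilde Y$ is $2$-invisible, contradicting (1).

(4) Since $H\subset\ker\omega$, we have
$\zz[\Gamma/H]\otimes\zz^\omega\cong\zz[\Gamma/H]$. Duality and Theorem
\ref{obstruction} give
\begin{equation}\label{dual}
H_{n-p}(H\backslash\widetilde Y;\zz)\cong H^p(Y;\zz[\Gamma/H])=0
\qquad\text{for }p\le2 .
\end{equation}
The group $\Gamma$ is infinite, because $H^0(\Gamma;\zz\Gamma)=0$. So
$\ker\omega$ contains a non-trivial cyclic subgroup $H$. For this subgroup
$H_1(H\backslash\widetilde Y;\zz)=H\ne0$, which excludes $n=3$.

If $n=4$, then \eqref{dual} for the trivial subgroup shows that $\widetilde Y$
has no homology in degrees $\ge2$. Hence it is contractible. If $\Gamma$
contained $\zz^2$, then $\ker\omega$ would contain a subgroup $H\cong\zz^2$, and
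$H_2(H\backslash\widetilde Y;\zz)=\zz$ would contradict \eqref{dual}.

(5) The first two cases follow from (4). In the third case we may therefore
assume that $M$ is aspherical. It is known that zero lies in the spectrum for a
closed oriented aspherical manifold whose fundamental group satisfies the strong
Novikov conjecture; see \cite{Lott} and \cite[Chapter 12]{Lueck}.
\end{proof}

When the $L^2$-Betti numbers vanish, we can bound the spectrum near zero from
below.

\begin{theorem}\label{capacity}
\begin{enumerate}
\item Let $Y$ be of finite type with
$b_1^{(2)}(\widetilde Y)=b_2^{(2)}(\widetilde Y)=0$. Suppose that $\Gamma$ is not
virtually cyclic and that $H^2(Y;\zz\Gamma)\ne0$. Then
$$c_1(\widetilde Y)\ge1/2,\qquad\text{that is,}\qquad\alpha_2(\widetilde Y)\le2.$$
\item The same bound holds for every finite $2$-complex $Y$ which is
$L^2$-acyclic and not homotopy equivalent to $S^1$. It is attained by the torus.
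\end{enumerate}
\end{theorem}

\begin{proof}
(1) If $\Gamma$ is virtually $\zz^2$, then
$c_1(\widetilde Y)=c_1(\Gamma)=1/2$ by \cite{LRS}. So we may assume that Theorem
\ref{injective}(3) applies.

Let $\delta$ be the coboundary map from $\ell^2$-cochains of degree $1$ to those
of degree $2$. Let $E_\lambda$ be the spectral projection of $\delta\delta^*$ for
$(0,\lambda^2]$, and let $F(\lambda)$ be its von Neumann trace. Suppose that
$\alpha_2(\widetilde Y)>2$. Then $F(\lambda)\le\lambda^a$ for some $a>2$ and all
small $\lambda$.

Let $\beta$ be a finitely supported integral $2$-cocycle on $\widetilde Y$. Since
$b_2^{(2)}(\widetilde Y)=0$, it lies in the closure of $\im\delta$. The
characteristic function $\chi_\sigma$ of a $2$-cell satisfies
$\|E_\lambda\chi_\sigma\|^2\le F(\lambda)$. Hence
$\|E_\lambda\beta\|^2\le\|\beta\|_1^2\,F(\lambda)$, and
$$\int_{0^+}^\infty\lambda^{-2}\,d\|E_\lambda\beta\|^2<\infty .$$
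This means that $\beta$ lies in $\im\delta$ itself. So $\iota^2$ is both zero and
injective, contradicting $H^2(Y;\zz\Gamma)\ne0$.

(2) Since $b_2^{(2)}(\widetilde Y)=0$, the second differential of
$C_*(\widetilde Y)$ is injective, and $Y$ is aspherical. Thus $\Gamma$ is
infinite and torsionfree, and $\Gamma\not\cong\zz$. In particular it is not
virtually cyclic. If $H^2(Y;\zz\Gamma)$ vanished, we would have $\cd\Gamma\le1$
\cite[VIII.6.7]{Brown}. By Stallings' theorem $\Gamma$ would be a non-abelian
free group, contradicting $b_1^{(2)}(\Gamma)=0$. So (1) applies.
\end{proof}

\begin{theorem}\label{kazhdan}
Let $\Gamma$ be an infinite group with property (T).
\begin{enumerate}
\item $\Gamma$ is not a $PD_3$-group.
\item If $\Gamma$ is finitely presented, then $H^2(\Gamma;\zz\Gamma)$ is free
abelian.
\item If $B\Gamma$ has a model of finite type and $b_2^{(2)}(\Gamma)=0$, then
$H^2(\Gamma;\zz\Gamma)=0$.
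\end{enumerate}
\end{theorem}

\begin{proof}
(1) Suppose that it is. Then $\Gamma$ is torsionfree and of type $FP$. Choose an
infinite cyclic subgroup $H\subset\ker\omega$. It has infinite index, so
$S=\Gamma/H$ has no finite orbit. By the Delorme-Guichardet theorem the
hypothesis of Theorem \ref{injective}(2) holds. We obtain an injection
$$\zz\cong H_1(H;\zz)\cong H^2(\Gamma;\zz S)\longrightarrow
H^2(\Gamma;\ell^2(S))\cong H_1(\Gamma;\ell^2(S)\otimes\zz^\omega).$$
The target is zero by Lemma \ref{uniform}, a contradiction.

(2) Let $Y$ be the complex of a finite presentation
$\langle s_1,\dots,s_n\mid R\rangle$. Write $\delta$ for its coboundary maps. We
claim that there is $\epsilon>0$ with the following property:
\begin{equation}\label{discrete}
\beta\in(\zz\Gamma)^R,\quad f\in\ell^2(\Gamma;\rr)^n,\quad
\|\beta-\delta f\|<\epsilon\quad\Longrightarrow\quad
\beta\in\delta\bigl((\zz\Gamma)^n\bigr).
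\end{equation}
Below, $O(\epsilon)$ denotes a quantity bounded by $\epsilon$ times a constant
which depends only on the presentation.

Put $\eta=\beta-\delta f$ and $U_j\xi=e^{2\pi if_j}\cdot s_j\xi$ for
$\xi\colon\Gamma\to\cc$. For $r\in R$, the operator $r(U)$ is multiplication by
$e^{2\pi i(\delta f)_r}=e^{-2\pi i\eta_r}$. So $\|r(U)-1\|\le2\pi\epsilon$ on
$\ell^2(\Gamma)$. Every relation is a consequence of $R$, so Lemma \ref{uniform}
applies to $U$ if $\epsilon$ is small.

Since $\Gamma$ is not amenable, there is $\kappa>0$, depending only on the
generators, with
\begin{equation}\label{gap}
\kappa\|\xi\|\le\bigl\|\,\delta|\xi|\,\bigr\|\le\|d_0\xi\|
\qquad\text{for }\xi\in\ell^2(\Gamma).
\end{equation}
For $w\in\mathbf 1+\ell^2(\Gamma)$ the vector $d_0w$ is square summable. By
\eqref{gap} there is a unique such $w$ minimizing $\|d_0w\|$. The nearest point
retraction of $\cc$ onto the unit disk is $1$-Lipschitz, fixes $1$ and commutes
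with rotations. Composing $w$ with it does not increase $\|d_0w\|$, so
$|w|\le1$.

Put $b=d_0w$. By minimality $d_0^*b=0$. Moreover
$(d_1b)_r=(e^{-2\pi i\eta_r}-1)w$, so $\|d_1b\|\le2\pi\epsilon$. Lemma
\ref{uniform} gives $\|b\|=O(\epsilon)$. The function $|w|-\mathbf 1$ is square
summable and its coboundary has norm at most $\|b\|$. By non-amenability again,
$\bigl\||w|-\mathbf 1\bigr\|=O(\epsilon)$.

For small $\epsilon$ we can therefore write $w/|w|=e^{2\pi iv}$ with
$v\in\ell^2(\Gamma;\rr)$, and $\|d_0e^{2\pi iv}\|=O(\epsilon)$. This means that
$f+\delta v=m+a$, where $m$ takes integer values and $\|a\|=O(\epsilon)$. By
\eqref{integral} we have $m\in(\zz\Gamma)^n$. The cochain
$$\beta-\delta m=\eta+\delta a$$
is integral and has norm $O(\epsilon)$. So it vanishes if $\epsilon$ is small,
which proves \eqref{discrete}.

By \eqref{discrete} the countable group $H^2(Y;\zz\Gamma)$ embeds as a discrete
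subgroup of the real Hilbert space $\ell^2(\Gamma;\rr)^R/\,\overline{\im\delta}$.
A subgroup of finite rank is then discrete in a finite-dimensional subspace, and
hence is finitely generated and free. By Pontryagin's criterion
\cite[Theorem 19.1]{Fuchs}, $H^2(Y;\zz\Gamma)$ is free abelian. So is its
subgroup $H^2(\Gamma;\zz\Gamma)$.

(3) If $b_2^{(2)}(\Gamma)=0$, every class in
$H^2(\Gamma;\zz\Gamma)\subset H^2(Y;\zz\Gamma)$ is represented by an element of
$\overline{\im\delta}$. By \eqref{discrete} the class is zero.
\end{proof}

Finally we show that the hypotheses of Theorem \ref{main} cannot be relaxed much.
The constructions are small modifications of those in \cite{FW,HRS}. Let $F_2$ be
the free group of rank two.

\begin{proposition}\label{examples}
\begin{enumerate}
\item There is a closed smooth $5$-manifold whose universal covering is
invisible.
\item There are a finite $2$-complex and a closed $3$-manifold, each with a
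connected, regular, invisible $F_2\times F_2$-covering. Hence in every dimension
$n\ge3$ there is a complete Riemannian manifold without zero in its spectrum.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $W$ be a compact oriented manifold with an invisible $\Gamma$-covering. Its
cohomology with coefficients in $\N(\Gamma)$ vanishes by Proposition
\ref{vanishing}. By Lefschetz duality and the long exact sequence of the pair,
the induced covering of $\partial W$ is invisible. We use this in both parts.

(1) By \cite{FW} there is a finite $3$-complex $Y$ with invisible universal
covering. Thicken its $2$-skeleton to a $6$-dimensional spin handlebody $W_2$.
Then $W_2$ arises from $\partial W_2$ by attaching handles of index $\ge4$, so
$\pi_2(\partial W_2)\to\pi_2(W_2)$ is onto. By general position the attaching
maps of the $3$-cells are represented by disjoint embedded $2$-spheres in the
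$5$-manifold $\partial W_2$. Their normal bundles have rank $3$ and $w_2=0$, so
they are trivial. Attaching $3$-handles gives $W\simeq Y$. The dual handles of
$W$ have index $\ge3$, so $\pi_1(\partial W)\cong\pi_1(W)$. Thus $\partial W$ is
the required manifold.

(2) Let $\Gamma=F_2\times F_2$, and let $A$ be the operator norm closure of
$\rr\Gamma$ in $\N(\Gamma)$. On the product of two $4$-regular trees the
Laplacians $\Delta_0$ and $\Delta_1$ are invertible, because $\Delta_0$ is
invertible on each factor. Hence $H_0(\Gamma;A)=H_1(\Gamma;A)=0$.

Let $B$ be a wedge of five circles, mapped to the four standard generators and to
the identity of $\Gamma$. Let $\widehat B$ be its $\Gamma$-covering. The
differential $A^5\to A$ of $A\otimes_{\zz\Gamma}C_*(\widehat B)$ is onto. Its
kernel is $P=P_0\oplus A$, where $P_0$ is the kernel of a surjection $A^4\to A$.
So $P\cong A^4$.

Since $H_1(\Gamma;A)=0$, the $\zz\Gamma$-module $L=H_1(\widehat B;\zz)$ generates
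$P$ over $A$. As $\qq\Gamma$ is dense in $A$, the rational span of $L$ is dense
in $P$. Being an $A$-basis is an open condition. After clearing denominators we
find a basis of $P$ consisting of four elements of $L$. Represent them by loops
in $\widehat B$, and attach $2$-cells to $B$ along their projections. The
resulting complex $Y$ has a $\Gamma$-covering whose chain complex over $A$ is
contractible. So this covering is invisible.

Thicken $Y$ to an oriented $4$-dimensional handlebody $W$. Its dual handles have
index $\ge2$, so $\pi_1(\partial W)\to\pi_1(W)\to\Gamma$ is onto. The
$\Gamma$-covering of $\partial W$ is therefore connected, and it is invisible.
Products with tori give the higher dimensions.
\end{proof}

\section{Final Remarks}

\begin{remark}
For complete Riemannian manifolds the answer to the zero-in-the-spectrum question
is now positive exactly in dimensions $\le2$, by \cite{Lott} and Proposition
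\ref{examples}(2). For universal coverings of finite complexes it is positive
exactly in dimensions $\le2$, by Theorem \ref{main}(1) and \cite{FW}. For
universal coverings of closed manifolds it is positive in dimensions $\le3$ and
negative in dimensions $\ge5$. In dimension $3$, Theorem \ref{main}(4) makes no
use of geometrization.
\end{remark}

\begin{remark}
The remaining case is that of closed $4$-manifolds. By Theorem \ref{main}, an
oriented counterexample would be aspherical, its fundamental group would contain
no $\zz^2$, and it would violate the strong Novikov conjecture. Its Euler
characteristic would be zero. We have not been able to exclude such a manifold.
\end{remark}

\begin{remark}
We do not decide whether there is an invisible group of type $F$. By Theorems
\ref{obstruction} and \ref{main}, such a group has dimension at least $3$, is not
a $PD_3$-group, and satisfies $H^2(\Gamma;\zz[\Gamma/H])=0$ for every amenable
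subgroup $H$. Our argument stops in degree $2$ because the exponential of a
$1$-cochain with integral coboundary is a representation, whereas the
exponential of a $2$-cochain is not.
\end{remark}

\end{document}
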